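\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}\newcommand{\ve}{\varepsilon}\newcommand{\s}{\sigma}
\newcommand{\PP}{\mathbf P}\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Embedded minimal surfaces with a lower bound\\ on the injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sequence of embedded minimal surfaces in $\R^3$, with injectivity radius bounded below and curvature blowing up, subconverges to a foliation by planes away from a discrete set of orthogonal lines. This removes the genus bound from a theorem of Colding and Minicozzi. We deduce two conjectures of Meeks, P\'erez and Ros. A complete embedded minimal surface in $\R^3$ has finite topology if and only if its injectivity radius grows at least linearly, and the singular case of the local picture theorem on the scale of topology does not occur.
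\end{abstract}

\section{Introduction.}

In this paper we combine the chord arc bound for embedded disks \cite{cm35,mt} with a Brownian motion argument to describe limits of minimal surfaces of unbounded genus. Our minimal surfaces are embedded, meaning injectively immersed. Unless we say otherwise, they may be disconnected or incomplete, or have boundary. For $x\in M$, the injectivity radius $I_M(x)$ is the supremum of the radii of the disks on which $\exp_x$ is defined and is a diffeomorphism. We write $|A|$ for the norm of the second fundamental form.

Points of $\R^3=\C\times\R$ are written $x=(z,x_3)$, and $\C$ is identified with $P_0=\{x_3=0\}$. Open balls in $\R^3$ and open disks in $\C$ are denoted by $\B(x,r)$ and $D(p,r)$, and $\B(r)=\B(0,r)$.

\begin{definition}
Fix $c_*\in(0,1]$. Let either $\cW=\emptyset$ and $\iota\equiv c_*$, or $\cW=\{0\}$ and $\iota(x)=c_*|x|$. A sequence of minimal surfaces $M_n$ is \emph{admissible} if, on each compact subset of $\R^3-\cW$, we have $I_{M_n}\ge\iota$ for $n$ large.
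\end{definition}

Our main result is a compactness theorem for such sequences.

\begin{theorem}[Parking garage limits in arbitrary genus]\label{main}
Let $M_n$ be admissible with $\cW=\emptyset$, and suppose that $|A_{M_n}|$ is not uniformly bounded on some compact set. After passing to a subsequence and rotating, there is a nonempty, uniformly discrete set $Z\subset\C$ such that:
\begin{enumerate}[1.]
\item Away from $Z\times\R$, the $M_n$ converge with locally bounded curvature to the foliation of $\R^3$ by horizontal planes.
\item The curvature blows up at every point of $Z\times\R$.
\end{enumerate}
\end{theorem}

Colding and Minicozzi proved this for disks \cite{cm23} and for bounded genus \cite{cm25}; the regularity of the singular set is due to Meeks \cite{me}. Without a genus bound, the best previous result is Theorem~1.4 of Meeks, P\'erez and Ros \cite{str}. It leaves open the possibility of nonflat leaves of infinite genus that spiral into a plane. Such spiraling does occur in a ball \cite{cm28}, so it can only be excluded by a global argument.

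Our first application is the Injectivity Radius Growth Conjecture of Meeks, P\'erez and Ros \cite{book}, which is listed as open in the recent survey \cite{pe}.

\begin{theorem}\label{growth}
A complete, connected, embedded minimal surface $M\subset\R^3$ has finite topology if and only if there is $c>0$ such that $I_M(x)\ge c|x|$ for all $x\in M$.
\end{theorem}

The closest earlier result is the characterization of finite total curvature by the bound $|A|\le C/|x|$ in \cite{rem}. Our second application, Theorem~\ref{picture}, is that item~6 of the local picture theorem on the scale of topology \cite{pic} never occurs, as conjectured in that paper.

Two ideas come from the proof of the chord arc bound by Meeks and Tinaglia \cite{mt}, which in turn follows \cite{cm35,mr13}. The first is that accumulating sheets give a stable limit, and hence a plane. We use it in the form given in \cite{str}. The second is to rescale at the first scale where a property fails, so that the limit has the property at all smaller scales. This drives Section~3. The new ingredient is Proposition~\ref{noend}, which says that helicoidal columns cannot end on a plane. The flux arguments of \cite{cm26,cm25} treat one or two columns, whereas we must allow an arbitrary infinite configuration.

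\section{Proof of Theorem~\ref{main}.}

We first state the known results that we use.

\begin{theorem}[Weak chord arc property, \cite{cm35}; Theorem~1.2 in \cite{mt}]\label{chord}
There is $\delta_*>0$ with the following property. If $\Sigma$ is a minimal disk whose closed intrinsic ball of radius $R$ about $x$ misses $\partial\Sigma$, then the component of $\Sigma\cap\B(x,\delta_*R)$ through $x$ has as its closure a compact disk with boundary in $\partial\B(x,\delta_*R)$.
\end{theorem}

By the convex hull property, the surfaces of an admissible sequence therefore meet $\B(x,\delta_*\iota(x)/16)$, for $n$ large, in disks with boundary on the sphere.

\begin{theorem}[Embedded minimal disks]\label{disks}\mbox{}
\begin{enumerate}[(a)]
\item \emph{(Corollary~0.4 in \cite{cm23}.)} There are $C>1$ and $\epsilon>0$ such that the following holds. Let $\Sigma_1,\Sigma_2\subset\B(Cr)$ be disjoint minimal surfaces with boundary in $\partial\B(Cr)$, both meeting $\B(\epsilon r)$, with $\Sigma_1$ a disk. Then $|A|\le1/r$ on the components of $\Sigma_1\cap\B(r)$ that meet $\B(\epsilon r)$.
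\item \emph{(Theorem~0.3 in \cite{cm21}.)} Given $\tau>0$, there are $N,C,\epsilon>0$ such that the following holds. Let $Cr<1<R/C$, and let $\Sigma\subset\B(R)$ be a minimal disk with boundary in $\partial\B(R)$. Suppose $\Sigma\cap\{|x_3|\le\epsilon|z|\}$ contains an $N$-valued graph over $r<|z|<1$ with gradient at most $\epsilon$. Then its middle sheet extends in $\Sigma$ to a $2$-valued graph over $r<|z|<R/C$ with gradient at most $\tau$.
\item \emph{(\cite{cm23,me,mr8}.)} Let $\Sigma_n$ be compact minimal disks through $0$, with $|A|(0)\ge1$ and boundaries diverging to infinity. A subsequence converges either smoothly with multiplicity one to a helicoid, or to a foliation by planes. In the second case the curvature blows up exactly along one orthogonal line, around which $\Sigma_n$ consists of two multivalued graphs spiraling together.
\end{enumerate}
\end{theorem}

\begin{theorem}[Theorem~1.4 in \cite{str}]\label{struct}
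An admissible sequence has a subsequence with a \emph{limit} $(\cL,S)$ in the following sense. The sets $S\subset\cL$ are closed in $\R^3-\cW$, and the curvature blows up at each point of $S$. Off $S\cup\cW$, the $M_n$ converge with locally bounded curvature to the minimal lamination $\cL-S$. Call a plane that is the closure of a leaf a \emph{plane of $\cL$}. Then:
\begin{enumerate}[(a)]
\item The planes of $\cL$ are parallel and their union is closed. Each point of $S$ lies on one of them, and each of them meets $S$ in a countable set.
\item Every limit leaf, and every leaf where the convergence has multiplicity greater than one, lies in a plane of $\cL$.
\end{enumerate}
\end{theorem}

We call the points of $S$ \emph{singular}, and we always rotate so that the planes of $\cL$ are horizontal.

\begin{lemma}\label{oneside}
There is $c_0>0$ such that the following holds. Let $P$ be a plane of $\cL$, let $x\in P$ and $0<r\le c_0\iota(x)$, and suppose $P\cap\B(x,r)$ misses $S$. Then $|A_{M_n}|\le1/(c_0r)$ in $\B(x,c_0r)$ for $n$ large.
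\end{lemma}

\begin{proof}
The $M_n$ contain graphs converging smoothly to $P\cap\B(x,r/2)$. Every other component of $M_n\cap\B(x,r/4)$ is a disk disjoint from this graph, so Theorem~\ref{disks}(a) applies.
\end{proof}

\subsection{Helicoidal columns.}

\begin{definition}\label{column}
Let $J$ be $(-r,r)$ or $(0,r)$. A minimal surface or lamination $\Sigma$ has an \emph{$(\ve,r)$-column} over $p\in\C$ if there are smooth functions $q\colon J\to\C$ and $\alpha\colon J\to(0,\infty)$, with $|q'|,|\alpha'|\le\ve^2$ and $|q|,\alpha\le\ve^2r$, such that:
\begin{enumerate}[1.]
\item In $D(p,r)\times J$, the tangent plane is vertical exactly on the \emph{axis} $\Gamma(t)=(p+q(t),t)$.
\item In $\B(1/\ve)$, $(\Sigma-\Gamma(t))/\alpha(t)$ is a single normal graph of $C^5$ norm at most $\ve$ over a helicoid $\{(se^{\pm i(\vartheta+\vartheta_0)},\vartheta): s,\vartheta\in\R\}$.
\item In $D(p,r)\times J$, $|\nabla x_3|\le3\ve$ wherever $|z-p-q(x_3)|\ge\alpha(x_3)/(2\ve)$.
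\end{enumerate}
The column \emph{ends at $p$} if $J=(0,r)$ and $q,\alpha\to0$ as $t\to0$.
\end{definition}

The next proof is a blow-up argument in the spirit of \cite{me}.

\begin{lemma}\label{exist}
For each small $\ve>0$ there is $r_0>0$ such that the following holds. Let $M_n$ have limit $(\cL,S)$, let $p\in S$, and let $r\le r_0\iota(p)$. Measure heights from $p$. Then, for $n$ large, $M_n$ has an $(\ve,r)$-column over $p$ with $J=(-r,r)$. Moreover $q_n(0),\alpha_n(0)\to0$.
\end{lemma}

\begin{proof}
We produce columns with $\alpha=\sqrt2/|A|$ on the axis. The last assertion then follows by letting $r\to0$.

Suppose this fails, and normalize $p=0$ and $\iota(p)=1$. We obtain $r_i\to0$ and surfaces $M_i$ with no such $(\ve,r_i)$-column. Each $M_i$ can be taken as far out as we wish in its admissible sequence, so we may assume:
\begin{enumerate}[(i)]
\item There is $o_i\in M_i$ with $|o_i|\le r_i/i$ and $|A|(o_i)\ge i/r_i$.
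\item If $x\in M_i\cap P_0\cap\B(1)$ is the center of a graph in $M_i$, of radius $1/i$ and gradient at most $1$ over $T_xM_i$, then $T_xM_i$ makes an angle less than $1/i$ with $P_0$.
\end{enumerate}
Indeed, if (ii) could not be arranged, a limit of such graphs would cross $P_0$ transversally along an arc. But $P_0$ is a leaf away from a countable set.

By Theorems~\ref{chord} and \ref{disks}(a), near $0$ the surface $M_i$ coincides with a single disk whose boundary lies on a sphere of fixed radius. Take $x_i\in M_i$ and $\varrho_i>0$ with $x_i\to0$, $\varrho_i\to0$ and $\varrho_i|A|(x_i)\ge1$. By Theorem~\ref{disks}(c), $(M_i-x_i)/\varrho_i$ subconverges to a helicoid or to a foliation with a singular line.

We claim that the axis of the helicoid, or the line, is vertical. In both cases Theorem~\ref{disks}(b) applies for any $\tau>0$. It gives a $2$-valued graph in $M_i$ with gradient at most $\tau$ over a plane orthogonal to the axis. Its outer radius is fixed, and its inner boundary tends to $0$. If the axis were not vertical and $\tau$ were small, this graph would cross $P_0$ in violation of (ii).

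Next suppose that $x_i\to0$ and that the planes $T_{x_i}M_i$ stay away from the horizontal. Let $\varrho_i$ be the largest number with $|A|\le1/\varrho_i$ in $\B(x_i,\varrho_i)$. By (i), $\varrho_i\to0$. The surfaces $(M_i-x_i)/\varrho_i$ have $|A|\le1$ in $\B(1)$, with equality at some point of the closed ball. Their limit is thus one of the two above. It is not the horizontal foliation, because of the tangent planes at $0$. Hence \emph{it is a vertical helicoid}.

On such a helicoid, the third component of the normal vanishes transversally and exactly on the axis, and $|A|$ is constant on the axis. So the points of $M_i\cap\B(3r_i)$ with vertical tangent plane form smooth curves, along which $q',\alpha'\to0$ uniformly and item~2 holds.

No two of these points have the same height. Otherwise their distance would be much greater than the value of $\alpha$ at either of them. Rescaling by this distance would give two singular points at the same height, whereas the singular line is vertical.

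The usual point-picking argument for $|A|$ in $\B(o_i,r_i/\sqrt i)$ gives a helicoid limit. So there is one such point with $|x|,\alpha=o(r_i)$. This proves item~1 and the bounds on $q$ and $\alpha$.

Finally, points violating item~3 would give a helicoid limit. On it $|\nabla x_3|\le\alpha/\rho$ at distance $\rho$ from the axis, which is a contradiction. Thus $M_i$ has a column for $i$ large, contrary to assumption.
\end{proof}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\begin{lemma}\label{coord}
There is $\ve_0>0$ such that the following holds. Suppose a minimal lamination has an $(\ve_0,20)$-column ending at $p$, and $D(p,20)-\{p\}$ lies in a leaf. Then there are a sign $\varsigma$ and a function $u>0$ on $[-7,7]\times(-\infty,\theta_*]$, with $u(\cdot,\theta_*)>1$, such that
\[
\Psi(s,\theta)=\big(p+se^{i\varsigma\pi\theta}+\chi(|s|)q(u),\,u\big)
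\]
is an embedding into a leaf. Its image contains all points of the lamination with $|z-p|\le7$ and $0<x_3\le1$. With $t(\theta)=u(0,\theta)$ and $a=\alpha(t(\theta))$, and with universal constants:
\begin{enumerate}[1.]
\item $u\to0$ as $\theta\to-\infty$. Over each $z$ with $2\le|z-p|\le7$, $\theta$ increases by $1$ from each sheet to the next one above it.
\item $a\le t'\le4a$ and $|a'|\le a\le1$. The metric is uniformly equivalent to $ds^2+(|s|+a)^2d\theta^2$. Also $|\nabla u|\ge\frac12$ where $|s|\le a$, and $(\Psi_s\times\Psi_\theta)_3$ has the sign of $\varsigma s$.
\item For $|s|\le1$,
\[
\langle\nabla\theta,\nabla u\rangle\,dA=\Big[\frac{u_\theta}{\pi(|s|+a)}+O\Big(|\nabla u|^2+\frac{a|\nabla u|}{|s|+a}\Big)\Big]ds\,d\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\zeta$ by $z=p+\zeta+\chi(|\zeta|)q(x_3)$, and write $\zeta=se^{i\varsigma\pi\theta}$ with $s\in\R$. On a helicoid, $(s,\theta)$ are smooth local coordinates, even across the axis. By item~2 of Definition~\ref{column}, the same holds on the leaves where $|\zeta|\le2\alpha$. Where $|\zeta|\ge\alpha$, the leaves are local graphs of bounded slope, and $\zeta$ is a bi-Lipschitz coordinate on them. The definition also gives $|\partial_sx_3|\le C\ve_0$ everywhere. On the axis, $dx_3/d\theta=\pi\alpha(1+O(\ve_0))$ for the right choice of $\varsigma$. We define $\Psi$ by following the curves $\theta=\text{const}$ out from the axis, up to $t(\theta_*)=10$. These curves cannot reach the leaf in $P_0$. Item~2 follows. Since $\alpha(t)\le t$, the variable $\theta$ is unbounded below.

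A curve $\theta=\text{const}$ can be followed back to the axis in only one way, so $\Psi$ is injective. Hence the inequality $u(-s,\theta+1)>u(s,\theta)$, which holds at $s=0$, holds for all $s$. As $\theta\to-\infty$, the sheets therefore decrease to a single-valued minimal graph over a punctured disk, with $0\le x_3\le C|z-p|$. The puncture is removable, so this graph lies in $P_0$ by the maximum principle.

Any point of the lamination with $|z-p|\le7$ and $0<x_3\le1$ that is off the axis thus lies above some sheet. Its curve $\theta=\text{const}$ stays above that sheet, and so reaches the axis at positive height. Hence the point is in the image of $\Psi$, and item~1 follows.

If $|s|\le a$, both sides in item~3 are $O(|\nabla u|)$. If $a\le|s|\le1$, the metric $|d\zeta+q'du|^2+du^2$ agrees with $|d\zeta|^2$ up to a relative error $O(|\nabla u|)$. For the metric $|d\zeta|^2$, the left side equals $u_\theta\,ds\,d\theta/(\pi|s|)$. This gives item~3.
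\end{proof}

The construction of $(s,\theta)$ works near the axis of any column. In particular, the lift of a circle around the axis does not close up.

\subsection{Averaging over the sheets.}

The following result is the heart of the paper.

\begin{proposition}[Columns do not end]\label{noend}
Let $Z\subset\C$ be closed and let $r>0$. Let $\cL\subset\{x_3\ge0\}$ be a minimal lamination of $\{x_3<2r\}-Z$ that has $P_0-Z$ as a leaf and has no limit leaf meeting $\{0<x_3<r\}$. Suppose that:
\begin{enumerate}[1.]
\item $\cL$ has an $(\ve_0,r)$-column ending at each point of $Z$.
\item For each $d>0$ there is $d'>0$ such that $|A|$ is bounded on $\{\dist(z,Z)\ge d,\ x_3\le d'\}$.
\end{enumerate}
Then $Z$ is empty.
\end{proposition}

The idea is as follows. Since $x_3$ is positive and harmonic, a Brownian particle that starts on a very low sheet rarely climbs to a fixed height. However, the columns spread the particle over more and more sheets, and a definite fraction of these sheets are high. We make this precise by averaging a convex function of $x_3$ over a widening window of sheets above a planar Brownian path.

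Assume $Z\ne\emptyset$ and rescale so that $r=20$. Distinct points of $Z$ are then at distance at least $20$. Let $\Omega=\{\dist(z,Z)\ge2\}$. We write $D$ and $\Delta_0$ for the Euclidean gradient and Laplacian in $z$.

By hypothesis~2 and the Harnack inequality, the sheets over $\Omega$ below some fixed height are graphs $x_3=u(z)$ over disks of a fixed radius, with $|Du|+|D^2u|\le Cu$. There are no limit leaves, and low sheets can be transported from a column along any path. So the heights of the sheets over each $z\in\Omega$ form a sequence decreasing to $0$.

\medskip\noindent\emph{The level of a sheet.}
Put $\omega_p=\frac{\varsigma_p}{\pi}(1-\chi(|z-p|))\,d\arg(z-p)$. Let $\omega$ be the primitive of $\sum_pd\omega_p$ given by radial integration, so that $|\omega|+|D\omega|\le C(1+|z|)$. A loop around $p$ shifts the ordered sheets by $2\varsigma_p$, which is also the period of $\omega$ on that loop. Hence there is a function $\theta$ on the low sheets over $\Omega$ that satisfies $d\theta=\omega$ and increases by $1$ from each sheet to the next. On $D(p,7)$ we have $\omega=\omega_p+d\beta_p$. We normalize $\beta_p$ so that $\theta-\beta_p$ is the coordinate of Lemma~\ref{coord}.

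\medskip\noindent\emph{The function to be averaged.}
Let $\delta>0$ be a small fixed number. For $\eta\in(0,\delta)$ put
\[
F(t)=\int_t^\infty\frac{\chi(2\tau/\delta)}{\tau+\eta}\,d\tau,\qquad f=F(x_3).
\]
Then $F=0$ on $[\delta,\infty)$, and $F(0)\to\infty$ as $\eta\to0$. Moreover
\begin{equation}\label{F}
|F'|\le\frac1{t+\eta},\qquad F''\ge\frac{|F'|}{t+\eta}\ge F'^2,\qquad F\le\delta|F'|\le2\delta^2F''.
\end{equation}
The minimal surface equation gives $|\Delta_0u|\le|D^2u||Du|^2$. So, for $\delta$ small, on the sheets over $\Omega$ we have
\begin{equation}\label{sub}
\Delta_0f\ge\tfrac12F''(u)|Du|^2\ge\tfrac12|Df|^2 .
\end{equation}

\medskip\noindent\emph{The window.}
Let $\Lambda$ be a large universal constant. Let $\varphi(\xi)$ be the probability density proportional to $\exp(-\xi^2/(2\Lambda)-\Lambda e^\xi)$. Since $-\varphi'/\varphi=\xi/\Lambda+\Lambda e^\xi$,
\begin{equation}\label{profile}
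c\,\varphi'(\xi)+\xi\varphi(\xi)\le0\qquad\text{for all }\xi\in\R,\ c\in[1/\Lambda,\Lambda].
\end{equation}
For a large number $\s_0$ and for $\ell\ge0$, put
\[
\lambda=\log\s_0,\qquad \s=\s(\ell)=(\s_0^2+2\lambda\ell)^{1/2},\qquad G_\s(\xi)=\s^{-1}\varphi(\xi/\s).
\]
For $z\in\Omega$ and $y\in\R$, define
\[
V(z,y,\ell)=\sum_{\text{sheets over }z}G_\s(\theta-y)\,f .
\]

From now on, the constants $c,C$ and those implied by $O(\cdot)$ are independent of $p$, $\s_0$ \emph{and $\eta$}. The constants $c_\eta,C_\eta$ may depend on $\eta$. We take $\s_0$ large depending on $\eta$, and $o(1)$ refers to $\s_0\to\infty$ with $\eta$ fixed.

\medskip\noindent\emph{A correction for the displacement of the axis.}
Let $\psi$ be a smooth radial function of integral $1$ supported in $D(0,\frac12)$. For $|w|<\frac12$, let $Q_w(z)=-iw\int_0^1\psi(z-p-\tau w)\,d\tau$, viewed as a vector field. If $g$ is harmonic on $D(p,1)$ and its conjugate satisfies $g^*(p)=0$, then
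\begin{equation}\label{Q}
\int\langle Q_w,Dg\rangle=g^*(p+w).
\end{equation}
In the coordinates of Lemma~\ref{coord}, extend $f$ by zero for $\theta>\theta_*$. Let $f_\pm(\theta)$ be the mean of $f(s,\theta)$ over $1\le\pm s\le2$. For $z\in D(p,1)$ put
\[
E(z,y,\ell)=\varsigma_p\int G_\s'(\theta+\beta_p(z)-y)\,(f_++f_-)(\theta)\,Q_{q(t(\theta))}(z)\,d\theta .
\]
Put $E=0$ outside these disks, and write $\dv E=\sum_{j=1}^2(\partial_j+\omega_j\partial_y)E_j$, where $\omega_1,\omega_2$ are the components of $\omega$.

\subsection{Passing through a column.}

Let $z_t$ be planar Brownian motion with generator $\Delta_0$. Let $\mu=\sum_p\chi(2|z-p|)$, and define
\[
dy_t=\omega\circ dz_t\quad\text{(Stratonovich)},\qquad d\ell_t=\mu(z_t)\,dt .
\]
A \emph{passage} starts at a point $z_0$ with $|z_0-p|=4$. It stops at the exit time $\tau$ from $D(p,R)$, where $R$ is independent and uniform in $[5,6]$.

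\begin{lemma}\label{passage}
There are $\kappa,C>0$ such that the following holds. For a passage starting at $(z_0,y,\ell)$ with $\s=\s(\ell)\le\s_0^{30}$, the random variable
\[
\xi=V(z_\tau,y_\tau,\ell_\tau)-V(z_0,y,\ell)-\int_0^\tau\big(\dv E+\kappa\lambda|E|^2\big)\,dt
\]
satisfies $\EE\,\xi\ge\kappa\Var\xi-C\s^{-2}$.
\end{lemma}

\begin{proof}
Replacing $y$ by $y-\beta_p(z)$, we may assume $\beta_p=0$ and $\omega=\omega_p$. Then $\dv E$ is the ordinary divergence.

Let $\rho=|z-p|$. Let $g$ be the Green function of $D(p,R)$ with pole $z_0$, averaged over $R$. Then $\Delta_0g=\nu-\delta_{z_0}$, where $\nu$ is the law of $z_\tau$ and has bounded density. We have $g\ge c(6-\rho)^2$ on $D(p,6)$. The function $g$ is bounded in $L^2$, and in $L^1$ of each diameter. On $D(p,3)$ it is harmonic with bounded derivatives.

Write $G=G_\s(\theta-y)$ and $H=|G'|/G+|\theta-y|/\s^2$, and put
\[
e(\theta)=\s^{-2}+\int_{-6}^6gF''(u)|\nabla u|^2(|s|+a)\,ds,\qquad\cD=\int Ge\,d\theta\ \ge\ \s^{-2}.
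\]
Call a quantity \emph{negligible} if it is bounded by $C\s^{-1}\sqrt\cD+o(1)\cD$. We write $\approx$ for equality up to a negligible quantity.

We have $\int H^jG\le C_j\s^{-j}$, $\int(G^{(j)})^2/G\le C_j\s^{-2j}$ and $e\le C_\eta$. The Cauchy--Schwarz inequality and a splitting at $H=\s^{-1/2}$ give, respectively,
\begin{equation}\label{neg}
\int HG\sqrt e\le C\s^{-1}\sqrt\cD,\qquad\int HGe\le2\s^{-1/2}\cD .
\end{equation}

\emph{Step 1: estimates on each level.} Put
\[
f_0=f(0,\theta),\qquad m=-f_0'\ge0,\qquad b=a+\s^{-3},\qquad k=\int_{-1}^1\frac{ds}{\pi(|s|+b)} .
\]
Then $c\le k\le C\lambda$ and $ak^{3/2}\le C$. By \eqref{F}, $\int_{-3}^3|\nabla f|^2(|s|+b)\,ds\le Ce$. The Cauchy--Schwarz inequality, together with Hardy's inequality near $|s|=6$, gives
\begin{equation}\label{level}
\begin{gathered}
|f-f_0|^2\le Ce\log(1+|s|/b)\quad\text{for }|s|\le2,\qquad\int_{-1}^1\frac{b|\nabla f|}{|s|+b}\,ds\le C\sqrt e,\\
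|f_\pm'|^2+\int_{0<\pm s<6}|f-f_\pm|^2\,ds\le Ce .
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{quad}
\int_{-3}^3|F'(u)||\nabla u|^2\,ds\le C(\sqrt e+e).
\end{equation}
To see this, let $h=\min(c,\sqrt e)$ with $c$ small. Where $|s|\le h(t+\eta)$ we have $|F'(u)|\le2/(t+\eta)$, so this part contributes at most $Ch$. Elsewhere $u+\eta\le C|s|/h$, so $|F'|\le C|s|F''/h$, and this part contributes at most $Ce/h$.

Now write $f=f_0+(f-f_0)$ and integrate the second term by parts in $\theta$. By \eqref{level} and $|b'|\le b$, any rapidly decreasing $W(\theta)$ satisfies
\begin{equation}\label{flux}
\iint_{|s|\le1}\frac{Wf_\theta}{\pi(|s|+b)}\,ds\,d\theta=-\int Wkm+O\Big(\int\big(|W|+k^{3/2}|W'|\big)\sqrt e\Big).
\end{equation}

\emph{Step 2: thick levels and the size of $E$.} Call $\theta$ \emph{thin} if $a\le\s^{-1/10}$, and \emph{thick} otherwise. On thin levels $k\ge c\lambda$. We claim that
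\begin{equation}\label{thick}
\lambda\int_{\rm thick}HGm+\lambda\Big(\int_{\rm thick}Gm\Big)^2=o(1)\cD .
\end{equation}
On the levels where $|F'(t)|\le\s^{-1/10}$ we have $\int m\le\s^{-1/10}$. There it suffices to use $HG\le C\s^{-2}$ and $G\le C\s^{-1}$.

On any other thick level, $F''(u)\ge F'(u)^2\ge\frac14\s^{-1/5}$ and $|\nabla u|\ge\frac12$ for $|s|\le c_\eta\s^{-1/10}$. Hence $e\ge c_\eta\s^{-2/5}$, and so $m\le C_\eta\s^{2/5}e$. On these levels, \eqref{neg} controls the first term of \eqref{thick}. For the second term, multiply the two bounds $\int Gm\le C_\eta\s^{2/5}\cD$ and $\int Gm\le C_\eta\s^{-1}$. This proves \eqref{thick}.

Taking $W=G$ in \eqref{flux} gives $\int Gkm\le C\sqrt{\lambda\cD}$. With \eqref{thick}, this yields $\lambda(\int Gm)^2\le C\cD$.

In the definition of $E$, replacing $f_\pm$ by $f_0$ costs $O(\s^{-1}\sqrt{\lambda\cD})$. We then integrate by parts, using $|\partial_\theta Q|\le Ct'$ and $f_0t'\le m$. This gives the first estimate in
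\begin{equation}\label{E}
\lambda\big(|E|^2+|\dv E|^2\big)\le C\cD,\qquad|\partial_y\dv E|\le C\s^{-1}\sqrt\cD ,
\end{equation}
where both are evaluated at the given $(y,\ell)$. For the second estimate, one integration by parts bounds the left side by $C\int|G'|(\sqrt e+f_0t')$, and $\int f_0t'\,d\theta=\int F\le\delta$.

\emph{Step 3: sums over sheets.} Let $W$ be one of $G$, $G'$, $G''$, $\lambda^{-1}\partial_\ell G$, and let $j=0,1,2,2$ respectively. If $\Pi$ is a $2$-periodic measure of mean zero and bounded mass per period, then
\begin{equation}\label{per}
\int Wf_\pm\,d\Pi=O(\s^{-j}\sqrt\cD).
\end{equation}
Indeed, two integrations by parts against periodic primitives of $\Pi$ bound the left side by $C\int(|W|+|W'|)|f_\pm'|+C_\eta\int|W''|$.

By \eqref{level} and Cauchy--Schwarz, we may replace $f$ by $f_\pm$ in a sum over sheets. By \eqref{per}, we may then replace the sum by an integral. Thus, in $L^2(\{2\le\rho\le6\})$,
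\begin{equation}\label{sum}
\sum_{\text{sheets}}Wf=[W]+O(\s^{-j}\sqrt\cD),\qquad[W]:=\tfrac12\int W(f_++f_-)\,d\theta .
\end{equation}
Since $\partial_\ell G=-\lambda\s^{-2}\partial_\theta((\theta-y)G)$, integration by parts and \eqref{level} give
\begin{equation}\label{means}
[G']=O(\sqrt\cD),\qquad[G'']\approx0,\qquad[\partial_\ell G]\approx-\lambda\s^{-2}\int(\theta-y)Gm .
\end{equation}

\emph{Step 4: Green's formula.} In this step $y$ and $\ell$ are fixed. Choose $r_1\in[2,3]$ such that $\int GF''|\nabla u|^2d\theta\le C\cD$ on both curves $s=\pm r_1$. In the plane,
\[
\int V\,d\nu-V(z_0)=\int_{\rho>r_1}g\,\Delta_0V+\oint_{\rho=r_1}(gV_\rho-Vg_\rho).
\]
Here $\Delta_0V=\sum\big(G\Delta_0f+2G'\langle D\theta,Df\rangle+G''|D\theta|^2f\big)$. The last two terms contribute negligibly, by \eqref{neg}, \eqref{sum} and \eqref{means}.

We compare the boundary integral with the flux of $G(g\nabla f-f\nabla g)$ out of the strip $|s|\le r_1$ of the surface. The integrands differ by $O(G(|F'|+F)|\nabla u|^2)$, so the integrals differ by $O(\delta\cD)$. This flux equals
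\[
\int_{|s|\le r_1}G(g\Delta f-f\Delta g)\,dA+I_1-I_2,
\]
where
\[
I_1=\int_{|s|\le r_1}G'g\langle\nabla\theta,\nabla f\rangle\,dA,\qquad I_2=\int_{|s|\le r_1}G'f\langle\nabla\theta,\nabla g\rangle\,dA .
\]
On the surface, with unit normal $n$, we have $\Delta f=F''|\nabla u|^2$ and $|\Delta g|=|D^2g(n,n)|\le C|\nabla u|^2$. We now fix $\delta$ small. By \eqref{F} and \eqref{sub}, up to negligible terms,
\begin{equation}\label{green}
\int V\,d\nu-V(z_0)\ge c\cD+I_1-I_2 .
\end{equation}

The part of $I_1$ with $|s|\ge1$ is negligible. On the rest we use item~3 of Lemma~\ref{coord}. We also replace $a$ by $b$, and replace $g$ by $\gamma(\theta)=g(p+q(t(\theta)))$, from which it differs by $O(|s|)$. The errors are negligible by \eqref{neg}, \eqref{level} and \eqref{quad}. Since $|\gamma'|\le Ca$, formula \eqref{flux} with $W=G'\gamma$ gives
\begin{equation}\label{I1}
I_1\approx-\int\gamma kG'm .
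\end{equation}

For $I_2$, orient $n$ along $\Psi_s\times\Psi_\theta$. Its horizontal part has length $|\nabla u|$, and $n_3=\varsigma\,\mathrm{sign}(s)+O(|\nabla u|^2)$. Therefore
\[
\langle\nabla\theta,\nabla g\rangle\,dA=\langle Dg,n\times\Psi_s\rangle\,ds\,d\theta=\big[-\varsigma\,\mathrm{sign}(s)\,\partial_sg^*+O(|\nabla u|^2)\big]ds\,d\theta .
\]
The error term contributes negligibly, by \eqref{F} and \eqref{quad}. By \eqref{level} we may replace $f$ by $f_\pm$ on $\pm s>0$. Integrating in $s$,
\[
I_2\approx-\varsigma\sum_\pm\int G'f_\pm\big[g^*(p\pm r_1e^{i\varsigma\pi\theta})-g^*(p+q(t(\theta)))\big]d\theta .
\]
The first term in brackets is $2$-periodic with mean zero. By \eqref{per} and \eqref{Q},
\begin{equation}\label{I2}
-I_2\approx-\int\langle E,Dg\rangle=\int g\,\dv E .
\end{equation}

\emph{Step 5: conclusion.} Let $Y=y_\tau-y$ and $U=\ell_\tau-\ell$. The variables $\tau$, $U$ and $\sup_{t\le\tau}|y_t-y|$ have bounded moments of all orders. We have $\EE U=\int g\mu\in[c,C]$. Also $\EE Y=0$, because $\omega_p$ is divergence free.

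For all values of their arguments, $V$, $\s E$ and $\s\dv E$ satisfy the bounds $|\partial_y^j\partial_\ell^i(\cdot)|\le C_\eta\lambda^i\s^{-j-2i}$ for $i+j\le3$. Taylor's formula in $(y,\ell)$, with \eqref{sum} and \eqref{means}, therefore gives
\begin{align*}
\EE\,V(z_\tau,y_\tau,\ell_\tau)-\int V\,d\nu&\approx\EE\big[YV_y+\tfrac12Y^2V_{yy}+UV_\ell\big]\\
&\approx-\lambda\s^{-2}\,\EE U\int(\theta-y)Gm .
\end{align*}
In the same way, \eqref{E} gives $\EE\int_0^\tau\dv E\,dt\approx\int g\,\dv E$ and $\lambda\,\EE\int_0^\tau|E|^2dt\le C\cD$. We combine these with \eqref{green}, \eqref{I1} and \eqref{I2}. Up to negligible terms,
\[
\EE\,\xi\ge(c-C\kappa)\cD-\lambda\,\EE U\int m\Big(\frac{\gamma k}{\lambda\,\EE U}\,G'+\frac{\theta-y}{\s^2}\,G\Big)d\theta .
\]
On thin levels, $\gamma k/(\lambda\EE U)$ lies between two universal positive constants. This fixes $\Lambda$, and the integrand is then nonpositive on thin levels by \eqref{profile}. The thick levels contribute negligibly, by \eqref{thick}. So $\EE\,\xi\ge c\cD-C\s^{-2}$ when $\kappa$ is small.

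It remains to show that $\Var\xi\le C\cD$. By \eqref{sum} with $W=G$, the variance of $V(z_\tau,y,\ell)$ is at most $C\cD$. By \eqref{sum}, \eqref{means} and $|V_y|\le C_\eta/\s$, we have $\EE(YV_y)^2\le C\cD$. The other Taylor terms are at most $C_\eta\lambda\s^{-2}$ in $L^2$. The time integral is $O(\sqrt\cD)$ in $L^2$, by \eqref{E} and the derivative bounds above. The lemma follows after decreasing $\kappa$.
\end{proof}

\subsection{Locating a good range of scales.}

Fix a unit disk $D_0$ disjoint from all the disks $D(p,7)$. Start $z_t$ uniformly in $D_0$, and kill it at rate $h\in(0,1)$ while it is in $D_0$. The killing time $T$ is finite by recurrence, and $z_T\in D_0$.

The law $\PP_h$ of the killed path is invariant under time reversal. Indeed, it is obtained from Wiener measure, with Lebesgue measure on the starting point and on $T$, by the symmetric weight
\[
\pi^{-1}h\,1_{D_0}(z_0)\,1_{D_0}(z_T)\exp\Big(-h\int_0^T1_{D_0}(z_t)\,dt\Big).
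\]
Let $\mathbf v=(y_T-y_0,\ell_T-\ell_0)$, and let $\|\mathbf v\|$ be the sum of the absolute values of its entries.

\begin{lemma}\label{scale}
There are arbitrarily large $X$ such that $\PP_h(X\le\|\mathbf v\|\le X^{10})\ge0.01$ for some $h$.
\end{lemma}

\begin{proof}
Suppose this probability is less than $0.01$ for all $h$ and all large $X$. Let $m_h$ be a median of $\|\mathbf v\|$. Since $\ell_t\to\infty$, we have $m_h\to\infty$ as $h\to0$.

The time spent in $D_0$ up to time $t$ is of order $\log t$ in probability \cite{kr}. Hence $T\le e^{C/h}$ with probability at least $3/4$. Also $\ell_t-\ell_0\le t$, and $\EE\sup_{t'\le t}|y_{t'}-y_0|\le Ct^{3/2}$ for $t\ge1$. Therefore $\log m_h\le C/h$. We will show that $m_{h/2}\ge m_h^4$ for $h$ small, which contradicts this bound on iteration.

Killing at rate $h/2$ amounts to ignoring each killing of rate $h$ with probability $\frac12$. So the increment for rate $h/2$ is $\mathbf v$ or $\mathbf v+\mathbf v'$, with equal probabilities. Here $\mathbf v$ has rate $h$. Given the past, $\mathbf v'$ is an increment of rate $h/2$ started at some point of $D_0$.

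Two Brownian motions started in $D_0$ can be coupled by reflection, in a time that is bounded in probability. So, for $h$ small and with conditional probability at least $0.99$, $\mathbf v'$ lies within a fixed distance of a variable with law $\PP_{h/2}$.

Put $w=m_h^4$ and $\Phi=\PP_{h/2}(\|\mathbf v\|\le w)$. By assumption, $\PP_h(\|\mathbf v\|\le w^2)\le0.51$. Suppose $\|\mathbf v+\mathbf v'\|\le w$. If $\|\mathbf v\|\le w^2$, then $\|\mathbf v'\|\le2w^2$, which has conditional probability at most $\Phi+0.02$. Otherwise $\frac12\|\mathbf v\|\le\|\mathbf v'\|\le2\|\mathbf v\|$, which has conditional probability at most $0.02$. Thus
\[
2\Phi\le0.51+0.51(\Phi+0.02)+0.02 .
\]
So $\Phi<0.4$, and $m_{h/2}\ge w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{noend}]
Take $X$ and $h$ from Lemma~\ref{scale}, and put $\s_0=X^{1/5}$. Choose $(y_0,\ell_0)$ independently of the path and uniformly in $[-\s_0^2,1-\s_0^2]\times[0,1]$. Time reversal preserves $\|\mathbf v\|$ and changes the sign of $y_T-y_0$. So the event
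\[
\mathcal A=\{X\le\|\mathbf v\|\le X^{10},\ y_T\ge y_0\}
\]
has probability at least $1/200$. On $\mathcal A$ we have $\s\le\s_0^{30}$ up to time $T$.

Cut the path into successive passages and the intervals between them. The times $0$ and $T$ lie in no passage. Let $K$ be large. We bound from below the three contributions to $V_T-V_0$, where $V_t=V(z_t,y_t,\ell_t)$.

\emph{Between passages.} Here $\ell$ is constant, and so is $\theta-y_t$ on each sheet. By \eqref{sub}, the drift of $V_t$ is at least $c$ times the rate of its quadratic variation. By the exponential martingale inequality, these intervals contribute at least $-K$, except with probability $e^{-cK}$.

\emph{The variables $\xi$.} Let $\xi_j$ and $\s_j$ belong to the successive passages that start with $\s\le\s_0^{30}$. In each of them, $\min(U,1)$ has conditional mean at least $c$. Hence
\[
\EE\sum_j\s_j^{-2}\le C\int_{\s\le2\s_0^{30}}\s^{-2}d\ell=C\lambda^{-1}\log(2\s_0^{29})\le C .
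\]
The Dubins--Savage inequality \cite{ds} concerns martingale differences $d_j$ with conditional variances $v_j$. It says that some partial sum of $\sum(d_j+\kappa v_j)$ is at most $-K$ with probability at most $1/(1+\kappa K)$. By Lemma~\ref{passage}, all partial sums of $\sum\xi_j$ therefore exceed $-2K$, except with probability $C/K$.

\emph{The correction term.} We use the forward--backward decomposition of Lyons and Zheng \cite{lz}. Let $\mathcal M=\int_0^T\langle E,dz_t\rangle$ be the It\^o integral, and let $\widehat{\mathcal M}$ be the It\^o integral along the reversed path. The Stratonovich integral $\mathcal M+\int_0^T\dv E\,dt$ changes sign under reversal. Hence $2\int_0^T\dv E\,dt=-\mathcal M-\widehat{\mathcal M}$.

So if $\int_0^T(\dv E+\kappa\lambda|E|^2)\,dt\le-K$, then $\mathcal M$ or $\widehat{\mathcal M}$ is at least $K+\kappa\lambda\int_0^T|E|^2dt$. For $\mathcal M$, this has probability at most $e^{-\kappa\lambda K}=\s_0^{-\kappa K}$.

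The same bound holds for $\widehat{\mathcal M}$ if the reversed path has law $\PP_h$ and $(y_T,\ell_T)$ is prescribed, because the integrand is then adapted. (Extend $E$ to $\ell<0$ by its value at $\ell=0$.) The map
\[
(\text{path},y_0,\ell_0)\mapsto(\text{reversed path},y_T,\ell_T)
\]
preserves the product of $\PP_h$ with Lebesgue measure. On $\mathcal A$, the point $(y_T,\ell_T)$ lies in a fixed set of area at most $CX^{20}$. So the correction term exceeds $-K$ on $\mathcal A$, except with probability $C\s_0^{100-\kappa K}$.

We can now fix $K$, independently of $\eta$ and $\s_0$, so that $V_T\ge V_0-4K$ at some point of $\mathcal A$.

Over $D_0$ we have $f\to F(0)$ as $\theta\to-\infty$. Since $y_0/\s_0\to-\infty$, it follows that $V_0=F(0)+o(1)$. On $\mathcal A$, either $y_T-y_0\ge X/2$ or $\ell_T\ge X/2$, and in both cases $y_T\ge-\s(\ell_T)$. Over $D_0$, the function $f$ vanishes above a fixed level. So $V_T\le F(0)\int_{-\infty}^1\varphi+o(1)$. Letting $X\to\infty$ gives
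\[
F(0)\int_1^\infty\varphi\le4K .
\]
This is false for $\eta$ small.
\end{proof}

\subsection{The proof of Theorem~\ref{main}.}

Theorem~\ref{main} is the case $\cW=\emptyset$ of the next result.

\begin{proposition}\label{foliate}
Let $(\cL,S)$ be the limit of an admissible sequence, and let $J$ be a component of $\R-x_3(\cW)$ that meets $x_3(S)$. Then every horizontal plane with height in $J$ is a plane of $\cL$. Moreover $S\cap(\C\times J)=Z\times J$ for some $Z\subset\C$, and the distance from a point $p$ on one of these lines to the others is at least $r_0\iota(p)$, with $r_0$ universal.
\end{proposition}

\begin{proof}
Over a compact subinterval of $J$ the function $\iota$ is bounded below. So Lemma~\ref{exist} gives $(\ve_0/2,r)$-columns with a fixed $r$. The tangent planes on their axes are vertical. Hence a plane of $\cL$ at distance less than $r$ from a singular point contains a singular point. By Theorem~\ref{struct}(a), $x_3(S)\cap J$ is closed in $J$.

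Suppose it is not all of $J$. After a translation, a reflection and a decrease of $r$, we may assume that $Z=S\cap P_0$ is nonempty and that $S$ misses $\{0<x_3<2r\}$. Then $\{0<x_3<r\}$ contains no plane of $\cL$, and so it meets no limit leaf. The columns of $M_n$ converge above $P_0$ to $(\ve_0,r)$-columns of $\cL$ ending at the points of $Z$. Lemma~\ref{oneside} gives hypothesis~2 of Proposition~\ref{noend} for $\cL\cap\{x_3\ge0\}$. This is a contradiction.

So all horizontal planes with height in $J$ are planes of $\cL$, and the limits of the axes lie in $S$. By items~2 and 3 of Definition~\ref{column} and the curvature estimate for graphs, the cylinder of a column contains no other singular points. By Lemma~\ref{exist}, $S$ is locally an $\ve^2$-Lipschitz graph over the $x_3$-axis for every $\ve$. So it consists of vertical lines, separated as stated.
\end{proof}

\section{Applications of Theorem~\ref{main}.}

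We need the following further results.

\begin{theorem}\label{known}\mbox{}
\begin{enumerate}[(a)]
\item \emph{(\cite{rem}.)} A minimal lamination of $\B(r)-\{0\}$ extends across $0$ if and only if $|x||A|$ is bounded near $0$.
\item \emph{(\cite{rem}.)} A complete embedded minimal surface on which $|x||A|$ is bounded has finite total curvature.
\item \emph{(Corollary~7.1 in \cite{rem}.)} The limit leaves of a minimal lamination of the complement of a closed countable set in $\R^3$ extend to complete stable surfaces, hence to planes.
\item \emph{(\cite{mr13}.)} A complete, connected, embedded minimal surface in $\R^3$ with positive injectivity radius is proper.
\end{enumerate}
\end{theorem}

\subsection{Limits with linearly growing injectivity radius.}

Fix $c_*$, and let $\cC$ be the set of limits $(\cL,S)$ of admissible sequences with $\cW=\{0\}$. We put $|A|=\infty$ on $S$. The set $\cC$ is invariant under dilations.

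By a diagonal argument, any sequence in $\cC$ subconverges to a member of $\cC$. The singular set of the limit consists of the points where $|A|$ blows up along the sequence, and the convergence is smooth elsewhere. The diagonal surfaces can be taken arbitrarily far out in their sequences. So the columns given by Lemma~\ref{exist} pass to the members of the sequence wherever these have no singular points. A \emph{blow-up} of $\cL$ is a limit of its dilations by factors tending to infinity.

Suppose $S$ has a point above $P_0$. By Proposition~\ref{foliate}, $\cL$ foliates the upper half-space and has $P_0$ as a plane. The separation estimate shows that $S\cap\{x_3>0\}$ is a single vertical half-line. By Lemma~\ref{exist}, any point of $S\cap P_0$ is the foot of this half-line. We call such an $\cL$ a \emph{half-garage}.

Let $\cC^+$ consist of the members of $\cC$ that have $P_0$ as a plane and have no singular point above it.

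\begin{proposition}\label{half}
If $(\cL,S)\in\cC^+$, then $S\cap P_0=\emptyset$, and $\cL\cap\{x_3\ge0\}$ extends across $0$ as a lamination.
\end{proposition}

\begin{proof}
Let $Z=S\cap P_0$. By Lemma~\ref{exist}, $\cL$ has an $(\ve_0,c|p|)$-column ending at each $p\in Z$. In particular, $|p-p'|\ge c|p|$ for distinct $p,p'\in Z$. No plane of $\cL$ can cross the axis of a column.

\emph{Step 1: every blow-up of $\cL$ lies in $\cC^+$.} For $j\in\mathbb Z$ put
\[
\Theta^+(j)=2^j\sup\{|A|(x):\ 2^j\le x_3\le2^{j+1},\ |z|\le x_3\}.
\]
Suppose a sequence in $\cC^+$ has $\Theta^+(j)\to\infty$ for every $j\le0$. Its limit is then a half-garage with foot $0$. Lemma~\ref{exist} applies along the half-line, and the tangent planes become horizontal elsewhere in $\{x_3\ge0\}-\{0\}$.

We apply this at each dyadic scale. It shows that there is $\Theta_0$ such that any member of $\cC^+$ with $\Theta^+(j)\ge\Theta_0$ for all $j\le0$ has an $(\ve_0,\frac12)$-column ending at $0$. Its singular points on $P_0$ then stay away from $0$. By Lemma~\ref{oneside}, Proposition~\ref{noend} applies to these points together with $0$, and gives a contradiction. By scaling:
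\begin{equation}\label{star}
\text{No member of $\cC^+$ has $\Theta^+(j)\ge\Theta_0$ for all sufficiently negative $j$.}
\end{equation}

Now suppose that some blow-up of $\cL$ is a half-garage. Then there are $j_i\to-\infty$ with $\Theta^+(j_i+j)\to\infty$ for each fixed $j\ge0$. Let $j_i'$ be the first integer after $j_i$ at which $\Theta^+<\Theta_0$. It exists for $i$ large by \eqref{star}, and $j_i'-j_i\to\infty$.

A limit of $2^{-j_i'}\cL$ has $\Theta^+(j)\ge\Theta_0$ for all $j<0$. By \eqref{star} it is a half-garage. Its foot is $0$, since otherwise $\Theta^+(j)$ would vanish for very negative $j$. But then $\Theta^+(j_i')\to\infty$ for $\cL$, a contradiction.

\emph{Step 2: the proposition holds if $Z$ does not accumulate at $0$.} By Step~1 and Lemma~\ref{oneside}, no blow-up has a singular point in $\{x_3\ge0\}$. So $|x||A|$ is bounded near $0$ on $\cL\cap\{x_3\ge0\}$, and this lamination extends across $0$ by Theorem~\ref{known}(a). Proposition~\ref{noend} and Lemma~\ref{oneside} then give $Z=\emptyset$.

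\emph{Step 3: $Z$ does not accumulate at $0$.} Suppose it does. If there were points $p_i\to0$ in $Z$ with $Z\cap\{|p_i|/i<|z|<|p_i|\}=\emptyset$, the limit of $\cL/|p_i|$ would contradict Steps~1 and 2. So, after replacing $\cL$ by a blow-up, there is $C$ such that $Z$ meets every annulus $R\le|z|\le CR$.

Fix $d>0$ small. We claim that, on the sheets $x_3=u(z)$ over $\{\dist(z,Z)\ge d|z|\}$,
\begin{equation}\label{slow}
|z||Du|/u\to0\qquad\text{as }u/|z|\to0 .
\end{equation}
Take a sequence of such points, rescale to $|z|=1$, and divide $u$ by its value there. By Lemma~\ref{oneside} and the Harnack inequality, we obtain in the limit a positive harmonic function $v$ on a covering of $\C-(Z'\cup\{0\})$. Here $Z'$ is the limit of the rescaled sets $Z$. Loops act on the ordered sheets by shifts. So the covering can be taken abelian, with each small loop about a point of $Z'$ acting as $\tau^{\pm1}$ for a single deck transformation $\tau$.

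We show that $v$ is constant by a classical argument for abelian coverings; see \cite{ls}. The set $Z'$ is uniformly discrete and coarsely dense for the metric $|dz|/|z|$. So $\tau$ moves every point a bounded distance in the hyperbolic metric, and it moves points near a puncture arbitrarily little. By the Harnack inequality, a minimal positive harmonic function is therefore multiplied by a constant under $\tau$, and this constant is $1$. By the Martin representation, $v$ is $\tau$-invariant. The quotient by $\tau$ is $\C$ or $\C-\{0\}$ with a discrete set removed, and so it is parabolic. Hence $v$ is constant, which proves \eqref{slow}.

Choose a path from a point $z_1$ to $0$ in $\{\dist(z,Z)\ge d|z|\}$ whose $|dz|/|z|$-length in each dyadic annulus is bounded. By \eqref{slow}, there is $\epsilon>0$ such that each sheet over the path satisfies $u\ge\frac12u(z_1)|z/z_1|^{1/2}$ for as long as $u\le\epsilon|z|$. So every sheet with $2^{-N}\le u(z_1)<\epsilon|z_1|$ reaches the cone $x_3=\epsilon|z|$ within the first $2N+O(1)$ dyadic annuli.

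Applying \eqref{slow} along a loop around a point of $Z$ shows that the ratio of consecutive heights over $z_1$ tends to $1$. So the number of these sheets, divided by $N$, tends to infinity. Hence arbitrarily many sheets reach the cone over a single dyadic annulus.

Rescale these annuli to unit size. By Step~1 the limit lies in $\cC^+$. It has a leaf above $P_0$ that is a limit leaf or has infinite multiplicity. By Theorem~\ref{struct}(b), this leaf is a horizontal plane. But the limit has singular points $p\in P_0$ with $|p|$ arbitrarily large. Their columns have height $c|p|$, and so they cross this plane. This contradiction completes the proof.
\end{proof}

\begin{lemma}\label{regular}
If $(\cL,\emptyset)\in\cC$, then $\cL$ extends across $0$ as a lamination.
\end{lemma}

\begin{proof}
If a plane of $\cL$ passes through $0$, apply Proposition~\ref{half} on both of its sides. Otherwise, by Theorem~\ref{struct}, $\cL$ is a properly embedded surface in a punctured ball. It has finite area there by the divergence theorem, and bounded area ratios by monotonicity. So its blow-ups have volume zero.

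By Propositions~\ref{foliate} and \ref{half}, a member of $\cC$ with a singular point contains a half-space. So no blow-up of $\cL$ has a singular point, and Theorem~\ref{known}(a) applies.
\end{proof}

\subsection{The proof of Theorem~\ref{growth}.}

We first recall the known implication. If $M$ has finite topology, then it is proper \cite{cm35}. Suppose $x\in M$ diverges and $I_M(x)/|x|\to0$. The shortest geodesic loop at $x$ is then an essential simple curve in an annular end. Together with the boundary of that end, it bounds a compact minimal annulus. The diameters of the two curves are arbitrarily small compared with their distance, which a catenoid barrier rules out.

Now suppose $I_M(x)\ge c_*|x|$. The constant sequence $M$ is admissible. It has no singular points, since $\alpha_n(0)\to0$ in Lemma~\ref{exist} is impossible for a constant sequence. By Lemma~\ref{regular}, $M$ has bounded curvature near $0$. So $M$ has positive injectivity radius, and it is proper by Theorem~\ref{known}(d).

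\begin{claim}\label{full}
If a limit $(\cL,S)$ of dilations $M_n$ of $M$ has $S\ne\emptyset$, then $\cL$ is the horizontal foliation and the closure of $S$ is one vertical line.
\end{claim}

\begin{proof}
By Proposition~\ref{half} there is a singular point off $P_0$, say below it. If there is also one above, we obtain two half-lines. Their feet agree, because a foot other than $0$ is a singular point. The claim then holds.

Otherwise $\cL\in\cC^+$. The foot of the lower half-line is then $0$, and $\cL\cap\{x_3\ge0\}$ extends across $0$. Fix $r$ small and $d\ll r$. For $n$ large, $M_n$ meets the cylinder $\partial D(0,r)\times[-d,d]$ in almost horizontal curves. Because of the column below $P_0$, a curve through height $-d/2$ does not close up. Being embedded, it rises with each turn when followed in one direction.

This curve cannot reach height $d$. Indeed, if leaves of $\cL$ accumulate on $P_0$ from above, then the low ones contain graphs over $D(0,2r)$. These give closed curves of $M_n$ on the cylinder, which block the spiral. If no leaves accumulate, then $M_n$ misses a horizontal circle of small positive height. So the curve has infinite length in a compact set, contrary to the properness of $M$.
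\end{proof}

Put $\Theta(j)=2^j\max\{|A_M|(x):2^j\le|x|\le2^{j+1}\}$. If $\Theta$ is bounded, then $M$ has finite total curvature by Theorem~\ref{known}(b), and hence finite topology. Otherwise, by Claim~\ref{full}, there are $j_i\to\infty$ with $\Theta(j_i+j)\to\infty$ for each $j\ge0$.

We show that then $\Theta(j)\to\infty$. Suppose $\liminf\Theta<\Theta_1<\infty$. Let $j_i'$ be the first integer after $j_i$ at which $\Theta<\Theta_1$. A limit of $2^{-j_i'}M$ has $\Theta(j)\ge\Theta_1$ for all $j<0$. By Lemma~\ref{regular} it has a singular point. By Claim~\ref{full} it is a foliation with one singular line, and the lower bound on $\Theta$ forces this line to pass through $0$. Then $\Theta(j_i')\to\infty$, a contradiction.

So every limit of $M/R$ as $R\to\infty$ is a foliation whose singular line passes through $0$. For $R$ large, after a rotation, $M/R$ is almost horizontal in $\B(3)$ away from a thin neighborhood of the $x_3$-axis. By Lemma~\ref{exist}, it has columns along $\frac18\le|x_3|\le3$, with axis $(q(t),t)$. Extend $q$ to $[-3,3]$ with small $C^1$ norm, and put $\zeta=z-q(x_3)$.

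We deform $(M/R)\cap\B(2)$ within $M/R$ in two stages. First, move each point with $|\zeta|>\frac14$ along the curve $\arg\zeta=\text{const}$ until $|\zeta|=\frac14$. This changes heights very little. The points with $|x_3|\ge\frac13$ now lie in two coordinate strips $|s|\le\frac14$, as in Lemma~\ref{coord}. Second, in each strip slide the points with $|t(\theta)|>\frac12$ in the $\theta$ direction until $|t(\theta)|=\frac12$. The result lies in $\B(1)$.

Thus $M\cap\B(2R)$ can be deformed within $M$ into $\B(R)$ for all large $R$. By iteration, every loop in $M$ is freely homotopic into one fixed compact subset. So $H_1(M)$ is finitely generated, and $M$ has finite topology. \qed

\subsection{The local picture on the scale of topology.}

Theorem~1.1 of \cite{pic} concerns a complete embedded minimal surface of injectivity radius zero in a homogeneously regular three-manifold. It produces rescaled compact pieces $M_n$, in ambient balls converging to $\R^3$, on which the injectivity radius function is at least $1-\frac1n$. Their limit is a properly embedded surface (item~4), a parking garage structure (item~5), or a singular lamination $\cL$ with a nonflat leaf (item~6).

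For item~6, that theorem and its detailed form in Section~4 of \cite{pic} give the following. The $M_n$ converge to $\cL$ with locally bounded curvature off a nonempty closed set $\Delta$. The closures of the flat leaves are horizontal planes, and their union contains $\Delta$. The points of $\Delta$ on each such plane are at mutual distance at least $1$.

\begin{theorem}\label{picture}
Item~6 of Theorem~1.1 in \cite{pic} does not occur.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be a component of the complement of the planes that contains a nonflat leaf, and let $L=\cL\cap\mathcal U$. By Theorem~\ref{known}(c), $L$ contains no limit leaf. So it is properly embedded in the slab or half-space $\mathcal U$, and it is two-sided.

Let $Z$ be the set of points of $\Delta\cap\partial\mathcal U$ across which $\cL\cap\overline{\mathcal U}$ does not extend as a lamination. Near a compact domain of $L$, the compact surface $M_n$ consists of finitely many ordered sheets, and each of them is therefore a graph. Hence $I_L\ge\min\{1,\dist(\cdot,Z)\}$.

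Suppose $Z$ meets a boundary plane, say $P_0$ with $\mathcal U$ above it. Dilations of $L\cup P_0$ about points $p\in Z\cap P_0$, by factors tending to infinity, form admissible sequences with $\cW=\{0\}$. For fixed $p$, one of their limits has a singular point, by Theorem~\ref{known}(a). This limit is a half-garage, by Proposition~\ref{half}. So, for any $\Theta_1\ge\Theta_0$, the function $\Theta^+$ of $L-p$ is at least $\Theta_1$ on arbitrarily long intervals of arbitrarily negative integers.

There is $j_0$, independent of $p$, such that this bound holds for all $j\le j_0$. Otherwise there are points $p_i$ and integers $j_i'\to-\infty$ such that it fails at $j_i'$ but holds at the preceding $i$ integers. The limit of $2^{-j_i'}((L\cup P_0)-p_i)$ then gives the contradiction found in Step~1 of Proposition~\ref{half}.

Take $\Theta_1$ large and $j_0$ very negative. As in that step, $L$ then has $(\ve_0,r)$-columns ending at all points of $Z\cap P_0$, with a fixed $r$. Hypothesis~2 of Proposition~\ref{noend} follows from the bound on $I_L$, Theorem~\ref{chord}, and Theorem~\ref{disks}(a) with $\Sigma_2\subset P_0$. This contradicts Proposition~\ref{noend}.

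So $Z=\emptyset$, and each component of $L$ is complete with injectivity radius at least $1$. By Theorem~\ref{known}(d), each component is proper in $\R^3$. But a connected proper minimal surface in a half-space is a plane \cite{hm}, while $L$ has a nonflat component.
\end{proof}

\end{document}
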